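# Adjoint cohomology and filtered deformations of simple linearly compact Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the even and odd parts of $H^2(L;L)$ for every infinite-dimensional simple linearly compact Lie superalgebra $L$ in Kac's list. In particular, the five exceptional superalgebras are rigid, as conjectured by Leites and Shchepochkina. As an application we classify the filtered deformations of these superalgebras for arbitrary degrees of the indeterminates. One of these deformations is a new algebra: for every even $n$, the superalgebra $SKO(n,n+1;1)$ deforms to a simple linearly compact Lie superalgebra that is not isomorphic to any member of the list.

## 0. Introduction

Kac [K2] classified the infinite-dimensional simple linearly compact Lie superalgebras by passing to associated graded algebras. The return from the graded algebra to the filtered one was carried out by Cheng and Kac [CK1] using generalized Spencer cohomology, and was supplemented in [CK3]. The resulting *standard list*, as reproduced in [CaK], consists of the series $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$, $SKO$, $SHO^\sim$, $SKO^\sim$ and of $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$.

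Filtered deformations involve only the even classes of positive degree in $H^2(L;L)$. Several other classes are known. The Moyal class of the Hamiltonian algebras goes back to Vey [V]. Lecomte and Roger [LR] found an obstructed class for divergence-free fields in dimension three. Kochetkov [Ko] and Leites and Shchepochkina [LS1] studied the family $SKO'(n,n+1;\beta)$, its singular deformations, and the extra deformation of $H(2,2)$. Konstein and Tyutin [KT] treated Poisson superalgebras of compactly supported functions. The closest work is [LS2], which describes deformation parameters for the series and conjectures that the exceptional superalgebras are rigid.

We determine $H^2(L;L)$ in all cases (Theorem 6.1). It vanishes except for the following algebras.

| $L$ | even dimension | odd dimension |
|---|---|---|
| $H(2n,m)$, other than the next three | 1 | 0 |
| $H(2,2)$ | 2 | 0 |
| $H(2,1)$, $H(2,3)$ | 1 | 1 |
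| $S(3,0)$, $S(3,2)$ | 1 | 0 |
| $SKO(n,n+1;\beta)$, $\beta\ne\frac{n-2}n,1,\frac{n+2}n$ | 1 | 0 |
| $SKO(n,n+1;1)$, $n\ge4$ even; $SKO(n,n+1;\frac{n+2}n)$, $n$ odd | 2 | 0 |
| $SKO(n,n+1;1)$, $n$ odd; $SKO(n,n+1;\frac{n+2}n)$, $n$ even | 1 | 1 |
| $SKO(2,3;1)$ | 3 | 0 |
| $SHO^\sim(n,n)$, $n\ge4$ even | 0 | 2 |
| $SKO^\natural(n,n+1)$, $n\ge 2$ even | 1 | 0 |

The table is to be read modulo the known isomorphisms [CaK], [LS1]. We regard $S(2,0)$, $SHO^\sim(2,2)$ and $SKO(2,3;-1)$ as $H(2,0)$, $H(2,1)$ and $H(2,2)$. We regard $SKO(2,3;\frac12)$ as $SKO(2,3;2)$, and both $S(2,1)$ and $SKO(2,3;0)$ as $HO(2,2)$.

The last line is a new series. It is a filtered deformation of $SKO(n,n+1;1)$ and does not occur in the standard list (Theorem 6.2). Thus Theorem 4.3 of [CK1] fails for $\beta=1$ and $n$ even; Remark 6.1 locates the error. The smallest member can be checked by hand from (2.5). We have not found these algebras in the literature.

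The table also differs from [LS1] in two respects: $H(2,1)$ and $H(2,3)$ have extra odd classes, and $HO(n,n)$ has none. From the table we deduce all filtered deformations, for all gradings defined by degrees of the indeterminates (Theorem 6.3). One of them shows that $E(3,8)$ is a filtered deformation of $S(3,2)$.

We do not claim that adding $SKO^\natural$ completes the classification. That would require re-examining the non-simple graded algebras of [K2] and [CK3], which we have not done.

Section 1 collects the cohomological tools, and Section 2 constructs the new series. The computations occupy Sections 3–5, and Section 6 contains the theorems. The ground field is $\mathbb C$, and all maps and cochains are continuous.

## 1. Preliminaries on cohomology and filtered deformations

We write $\delta$ for the coboundary operator. If $L$ acts transitively on a formal supermanifold, $L_0$ denotes the stabilizer of the origin. Formulas involving general elements are written for even elements of the Grassmann envelope of $L$; this fixes all signs. We use the following standard facts (cf. [F]).

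**(A)** A module of tensor fields with fibre $V$ is coinduced from $L_0$, and its cohomology is $H^*(L_0;V)$. The isomorphism is restriction to $L_0$ followed by evaluation at the origin. If $L=\mathfrak g_-\oplus L_0$ with $\mathfrak g_-$ a subalgebra, the inverse extends a cochain to a $\mathfrak g_-$-invariant cochain vanishing on $\mathfrak g_-$.

**(B)** If a reductive subalgebra $\mathfrak a\subset L_{\bar0}$ acts completely reducibly, cohomology is computed by $\mathfrak a$-invariant cochains. A class in $H^2$ then has an invariant representative vanishing on $[\mathfrak a,\mathfrak a]$.

**(C)** Let $\mathcal O=\mathbb C[[x_1,\dots,x_r]]$, and let $\mathfrak t\subset L$ be the span of the translations $\partial_i=\partial/\partial x_i$. Let $\mathfrak a\subset L_{\bar 0}$ be semisimple and normalize $\mathfrak t$. Suppose that $M\cong\mathcal O\otimes U$ as a $\mathfrak t$-module. Then $H^2(L;M)$ is computed by cochains that are invariant under $\mathfrak a+\mathfrak t$ and vanish on it. This follows from the Poincaré lemma and the Hochschild–Serre spectral sequence. We call such cochains *reduced*. They are differential operators with constant coefficients, so they are determined by polynomial symbols, that is, by their values on exponentials $e^u,e^v$. Weyl's first fundamental theorem applies to these symbols.

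**(D)** A cocycle with trivial coefficients that is non-zero on pairwise commuting elements is not a coboundary.

For the closed forms $\Omega^k_{cl}$, $1\le k\le r$, the de Rham resolution gives
$$H^q(\mathfrak t;(\Omega^k_{cl})^*)=\Lambda^{q-k}\mathfrak t^*\ \ (q\le r),\qquad H^q(\mathfrak t;\mathrm{Hom}(N,\Omega^k_{cl}))=H^{q+k}(\mathfrak t;N^*)\ \ (q\ge1).\tag{1.1}$$
Note that $\mathcal O/\mathbb C\cong\Omega^1_{cl}$ and $\mathcal O\cong\Omega^r_{cl}$.

**Lemma 1.1.** *Let $r\ge2$. Let $\mathfrak a$ be as in (B), normalize $\mathfrak t$, and have no invariants in $S^2\mathfrak t^*$. Suppose that $L^*$ embeds in a free $S(\mathfrak t)$-module. Then the restriction $H^q(L;\mathbb C)\to H^{q-1}(\mathfrak t;L^*)^{\mathfrak a}$ is injective for $q=2,3$.*

*Proof.* Let $c$ be an invariant cocycle in the kernel. For $q=3$ its restriction is the coboundary of an invariant $b:\mathfrak t\to L^*$. By hypothesis $b$ is skew on $\mathfrak t\times\mathfrak t$, so it extends to a 2-cochain on $L$. The corresponding statement for $q=2$ is obvious. Hence we may assume that $c$ vanishes when $q-1$ arguments lie in $\mathfrak t$.

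Put $M=(L/\mathfrak t)^*$ and embed it in a free module $G$. By the Hochschild–Serre spectral sequence it suffices to show that $H^0(\mathfrak t;M^{\otimes q})=0$ and $H^1(\mathfrak t;M\otimes M)=0$. The tensor product of $G$ with any module is free, so it has no cohomology in degrees $0$ and $1$. This gives the first equality. It also gives $H^1(\mathfrak t;M\otimes M)=H^0(\mathfrak t;(G/M)\otimes M)\subset H^0(\mathfrak t;(G/M)\otimes G)=0$. ∎

**Lemma 1.2.** *Let $L$ be the completion of a $\mathbb Z$-graded Lie superalgebra of finite depth with finite-dimensional components. Let $H_+$ be the part of $H^2(L;L)_{\bar0}$ of positive degree. If $H_+=0$, every filtered deformation is trivial. If $\dim H_+=1$, there is at most one non-trivial filtered deformation.*

*Proof.* If two deformed brackets agree in degrees less than $j$, their difference in degree $j$ is a cocycle. If it is a coboundary, a change of splitting removes it, and such changes converge. The coefficient of the only possible non-trivial class is made $0$ or $1$ by the grading automorphisms. ∎

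## 2. The odd series and a new example

Let $n\ge2$ and $P=\mathbb C[[x_1,\dots,x_n]]\otimes\Lambda(\xi_1,\dots,\xi_n)$. Put
$$\eta=\xi_1\cdots\xi_n,\qquad \Phi=\sum x_i\xi_i,\qquad \Delta=\sum\partial_{x_i}\partial_{\xi_i},\qquad E=N_x+N_\xi,$$
where $N_x$ and $N_\xi$ count degrees. Let $\ell(f)$ be the coefficient of $\eta$ in $f$.

An odd operator $D$ of order two with $D^2=0$ and $D1=0$ defines an odd Poisson bracket by
$$D(fg)=Df\cdot g+(-1)^{|f|}\big(f\cdot Dg+[f,g]\big),\tag{2.1}$$
and $D$ is a derivation of this bracket [Kz]. The Lie parity is opposite to the parity $|f|$. For closed $f,g$ we have $[f,g]=(-1)^{|f|}D(fg)$. So $\operatorname{Im}D$ is a subalgebra, and it acts trivially on the cohomology of $D$.

For $D=\Delta$ the cohomology is $\mathbb C\eta$. We have $HO(n,n)=P/\mathbb C$ and $SHO(n,n)=\Delta P/\mathbb C$.

Now adjoin an odd variable $\tau$ and an invertible even variable $t$. Put $F^k=t^{1-k}P[\tau]$ and $F=\bigoplus F^k$, and let
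$$D=t^{-1}\big(\Delta+(E-n\beta+2-2t\partial_t)\partial_\tau\big).$$
We suppress the powers of $t$, so that $D:F^k\to F^{k+1}$ is $\Delta+(E-n\beta+2k)\partial_\tau$. Since $\Delta E=(E+2)\Delta$, we have $D^2=0$. For $f\in F^0$ and $g\in F^k$,
$$[f,g]=[f,g]_P+(E-2)f\cdot\partial_\tau g+(-1)^{|f|}\partial_\tau f\cdot(E+2k-2)g.\tag{2.2}$$
Thus $F^0=KO(n,n+1)$, with the sign of the bracket opposite to that in [CK1]. The module $F^k$ consists of densities and is coinduced from a character $\chi_k$. The closed element $h=-\tau-\beta\Phi\in F^0$ acts on $F^k$ as
$$(1+\beta)N_x+(1-\beta)N_\xi+2\tau\partial_\tau+2k-2,$$
so $\chi_k(h)=2k-2$.

Let $Z^k\supset B^k$ be the closed and the exact elements of $F^k$, and let $\mathcal H^k=Z^k/B^k$. Filtering by the degree in $\tau$ gives
$$\mathcal H^k=\mathbb C\tau\eta\ \text{ if } n\beta=n+2k,\qquad \mathcal H^k=\mathbb C\eta\ \text{ if } n\beta=n+2k-2,\qquad \mathcal H^k=0\ \text{ otherwise.}\tag{2.3}$$
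In the notation of [CK1], $Z^0=SKO'(n,n+1;\beta)$ and $B^0=SKO(n,n+1;\beta)$.

**Proposition 2.1.** *Let $\zeta\in F^1$ be even, with $D\zeta=0$ and $\zeta^2=0$. Then $(1-\zeta)B^0$ is a subalgebra of $F^0$. Transported to $B^0$, its bracket is*
$$[f,g]_\zeta=(-1)^{|f|}D\big((1-\zeta)fg\big).\tag{2.4}$$
*The same holds for $(P,\Delta)$.*

*Proof.* By (2.1), $\tilde D=(1-\zeta)D(1+\zeta)$ equals $D+[\zeta,\cdot]$. So $\tilde D$ satisfies (2.1) with the same bracket, and its image in $F^0$ is $(1-\zeta)B^0$. Applying $\tilde D$ to $(1-\zeta)^2fg$ gives (2.4). ∎

For $(P,\Delta)$ and $\zeta=\eta$, with $n$ even, we obtain $SHO^\sim(n,n)$. For $\beta=\frac{n+2}n$ and $\zeta=\tau\eta$, with $n$ odd, we obtain $SKO^\sim(n,n+1)$. By (2.3) there is one more value of $\beta$ for which $\mathcal H^1\ne0$.

**Definition.** For $n$ even and $\beta=1$, put $SKO^\natural(n,n+1)=(1-\eta)B^0$.

This is a filtered deformation of the simple algebra $SKO(n,n+1;1)$, so it is simple. By (2.4) its even part is undeformed, and
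$$[h,1]_\eta=-2+2\eta,\qquad[h,\eta]_\eta=-2\eta.$$
Hence $\operatorname{ad}h$ has a Jordan block.

For $n=2$ there is an elementary model. Let $U=\mathbb C^2$ have a symplectic form $\langle\,,\rangle$, and let $A\in\operatorname{End}U$ have trace $-1$. Identify $W_2=W(2,0)$ with $\Omega^1$ by $X\mapsto\iota_X(dx_1\wedge dx_2)$. Let $L_A$ have even part $W_2$ and odd part $\mathcal O\otimes U$, with
$$[X,f]=X(f)+\operatorname{div}X\cdot Af,\qquad[f,g]=\langle df,Ag\rangle+\langle dg,Af\rangle.\tag{2.5}$$
The second bracket is $W_2$-invariant because $\langle Ay,z\rangle+\langle y,Az\rangle=-\langle y,z\rangle$. If $X=\langle df,Af\rangle$ and $J$ is the Jacobian of $f$, then $\operatorname{div}X=J$ and $X(f)=-J\,Af$. So $[[f,f],f]=0$, and $L_A$ is a Lie superalgebra.

For $\beta\ne0,-1$, the algebra $SKO(2,3;\beta)$ is $L_A$ with $A=\operatorname{diag}(-\frac1{1+\beta},-\frac\beta{1+\beta})$. For $A=\operatorname{diag}(0,-1)$ we get $L_A=P$. In (2.4), with $\beta=1$ and $\zeta=\eta$, the correction to $[X,g(x)]$ is a non-zero multiple of $D(\tau\eta\,g\operatorname{div}X)$, and the correction to $[g(x),g'(x)]$ is a multiple of $d(gg')$. So $SKO^\natural(2,3)$ is $L_A$ with $A$ the *Jordan block* of eigenvalue $-\frac12$.

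## 3. Calculation of $H^2$ for the odd series, $n\ge3$

Let $R(a,p)$ be the part of $\operatorname{Ker}\Delta$ of degree $a$ in $x$ and $p$ in $\xi$. It is non-zero for $p<n$ and for $(a,p)=(0,n)$. It is an irreducible $sl_n$-module of highest weight $a\pi_1+\pi_{n-p}$, where $\pi_0=\pi_n=0$ [CK1, §4]. For $f\in R(a,p)$ we have $\Delta(\Phi f)=(n+a-p)f$.

Besides modules $R(a,p)$, the algebras $HO$ and $SKO$ contain second copies $R'(a,p)$, $p<n$. These consist of the elements $\Phi f$ and $\tau f+\frac{n\beta-a-p}{n+a-p}\Phi f$, respectively. Comparing highest weights, invariant pairings exist only between the following types:
$$(0,p),(0,q)\ \text{ with } p+q\in\{0,n,2n\};\qquad(1,0),(0,1);\qquad(1,1),(1,1).\tag{3.1}$$

In this section, 2-cocycles on $L_0$ are taken to be $sl_n$-invariant and to vanish on $sl_n=R(1,1)$. Let $z_A=\xi_A$ be a monomial in the $\xi_i$. In $SKO$, let $y_A$ be its copy in $R'(0,|A|)$.

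**Lemma 3.1.** *Let $c$ be such a cocycle with one-dimensional coefficients. Consider the following families of pairs with $|A|+|B|=n$:*

- *$(z_A,z_B)$ with $|A|,|B|\ge2$;*
- *$(y_A,z_B)$ with $|A|\ge1$ and $|B|\ge2$;*
- *$(y_A,y_B)$ with $|A|,|B|\ge1$.*

*On each family, $c$ is a constant multiple of the Berezin pairing $\ell(\xi_A\xi_B)$. On the third family it vanishes.*

*Proof.* By invariance, $c=w(|A|)\,\ell(\xi_A\xi_B)$. Take $f=x_k\xi_i\xi_j$ with $i,j,k$ distinct. By (3.1), components of type $(1,p)$ with $p\ge2$ pair with nothing; in particular $c(f,\cdot)=0$. Modulo such components, $f$ acts on the labels $\xi_A$ as $\xi_i\xi_j\partial_{\xi_k}$, which preserves the Berezin pairing.

Take $A\cap B=\{k\}$, with $A\cup B$ the complement of $\{i,j\}$. The cocycle identity for $f$ and the elements labelled $A$ and $B$ gives $w(|A|+1)=w(|A|)$. Finally, $y_A$ has Lie parity $|\xi_A|$. So on the third family the pairing is supersymmetric, whereas $c$ is skew. ∎

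Since $\ell$ vanishes on $\Delta P$, the cochains $\psi_q(f_1,\dots,f_q)=\ell(f_1\cdots f_q)$ are cocycles on $\Delta P$. Indeed, $\delta\psi_q=\pm\ell(\Delta(f_0\cdots f_q))$. When we use Lemma 1.1 below, $\mathfrak t$ is the span of the $\xi_i$.

**Proposition 3.1.** *$H^2(L;L)=0$ for $L=HO(n,n)$ and $L=SHO(n,n)$, $n\ge3$.*

*Proof.* Let $L=HO(n,n)$. For every $n\ge2$, (1.1) shows that $H^2(\mathfrak t;L^*)$ lies in a sum of positive tensor powers of $\mathfrak t^*$. So it has no $gl_n$-invariants, and $H^3(L;\mathbb C)=0$. It remains to show that $H^2(L;P)=H^2(L_0;\mathbb C)$ vanishes.

By (3.1), a $gl_n$-invariant cocycle is supported on $R'(1,0)\times R'(0,1)$ and $R'(1,1)\times R'(1,1)$. Let $f=x_1^2$. Then $c(f,\cdot)=0$, and $\operatorname{ad}f$ supercommutes with $\Delta$. For the odd element $u=\Phi\xi_1$, the identity on $(f,u,u)$ gives $c([f,u],u)=0$, which kills the first pairing. The identity on $(f,\Phi\xi_1\xi_2,\Phi x_2\xi_1)$ kills the second.

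Now let $L=SHO(n,n)$, and put $B=\Delta P$ and $Z=\operatorname{Ker}\Delta$. As a $\mathfrak t$-module, $B=\bigoplus_{k=1}^n\Omega^k_{cl}$. By Lemma 1.1, $H^3(L;\mathbb C)$ and $H^3(B;\mathbb C)$ embed compatibly in the one-dimensional space coming from $k=2$. The cocycle $\psi_3$ on $B$ has contraction $\psi_2$ with the central element $1$, and $\psi_2$ is non-trivial by (D). So $\psi_3$ spans $H^3(B;\mathbb C)$ and does not come from $L$. Hence $H^3(L;\mathbb C)=0$.

There are no invariants in $L_0$, so $H^1(L;P)=0$. By Lemma 3.1, $H^2(L;P)=H^2(L_0;\mathbb C)$ is spanned by the restriction of $\psi_2$, which is a cocycle on $L$. Therefore $H^2(L;P/\mathbb C)=0$. The sequence $0\to Z/\mathbb C\to P/\mathbb C\to B\to0$ now shows that $H^1(L;B)\to H^2(L;Z/\mathbb C)$ is onto.

The space $H^1(L;B)$ is a quotient of $H^0(L;P/B)$, so it is spanned by $\operatorname{ad}\eta$ and $\operatorname{ad}\Phi$. Up to sign, these lift through $\Delta$ to
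$$b(f)=\eta(f-f(0)),\qquad b'(f)=\tfrac{a-p}{n+a-p}\Phi f\quad(f\in R(a,p)).$$
Evaluate $\ell\circ\delta b$ and $\ell\circ\delta b'$ on the pairs $(x_1,\xi_1)$ and $(\xi_1,\xi_2\cdots\xi_n)$, both of which commute in $L$. The values are $(\pm1,0)$ and $(0,\pm n)$. By (D), the map $H^2(L;Z/\mathbb C)\to H^2(L;Z/B)$ is injective. Since $L$ is perfect, its kernel is $H^2(L;L)$. ∎

**Proposition 3.2.** *For $L=SHO^\sim(n,n)$, $n\ge4$ even, $H^2(L;L)$ is purely odd of dimension two.*

*Proof.* The kernel of $\tilde\Delta$ is $L\oplus\mathbb C1$. So there is an exact sequence $0\to L\oplus\mathbb C\to P\to L\to0$ whose last map is odd. The functional $\tilde\ell(f)=\ell((1+\eta)f)$ vanishes on $L$, so $\tilde\psi(f,g)=\tilde\ell(fg)$ is a cocycle. By Lemma 1.1 and (D), it spans $H^2(L;\mathbb C)$.

The only invariant in $L_0$ is the odd element $1-\eta$, and $e(f)=f(0)$ is a character of $L_0$. So $H^1(L;P)=\mathbb Ce$. By (3.1) and Lemma 3.1, $H^2(L;P)$ has the basis $\tilde\psi$, $e\cup e$.

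The derivation $N=N_x-1$ preserves $L$ and represents $-e$. Since $H^0(L;L)=0$, the map $H^1(L;L)\to H^1(L;P)$ is therefore bijective. The class $\tilde\psi$ has constant values, so it is killed by $\tilde\Delta$. The class $e\cup e$ is represented by $Nf\cdot Ng$, whose image $\pm[Nf,Ng]$ is the coboundary of $\pm N^2/2$. We obtain the exact sequence
$$0\to H^1(L;L)\to H^2(L;L)\oplus H^2(L;\mathbb C)\to H^2(L;P)\to0.$$
Thus $\dim H^2(L;L)=1+2-1$. The first map is odd, and $H^2(L;P)$ is odd because $1\in P$ is odd. ∎

**Lemma 3.2.** *Let $L=SKO(n,n+1;\beta)$, $n\ge3$. Then $H^1(L;F^k)=0$ for $k\ne1$, and $\dim H^1(L;F^1)=1$. Moreover $H^2(L;F^0)=0$ unless $(n,\beta)=(4,\frac12)$. In that case $D:H^2(L;F^0)\to H^2(L;F^1)$ is injective.*

*Proof.* We work on $L_0$ with $gl_n$-invariant cochains. By (2.2), for $a=|A|$ and $b=|B|$,
$$[y_A,z_B]=-\kappa(a,b)\,\xi_A\xi_B,\qquad\kappa(a,b)=\frac{bn(1-\beta)}{n-a}-2.$$
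The $sl_n$-invariants of $L_0$ are $h$ and, if $\beta\ne\frac{n-2}n$, also $\eta$. In that case $\eta$ is a multiple of $[y_1,z_{2\cdots n}]$. So an invariant 1-cocycle is supported on $h$, which forces $\chi_k(h)=0$. This proves the statement on $H^1$.

A 2-cocycle $c$ with values in $\chi_0$ pairs elements whose $h$-eigenvalues add up to $-2$. This excludes the last two types in (3.1) and the pair $(h,h)$. The identity on $(y_1,z_{2\cdots n},\eta)$ gives $c(\eta,\eta)=0$. There remain pairs with $p+q=n$. If $e\in\{0,1,2\}$ of the two members are $y$'s, then $n\beta=n-2+2e$.

If $e=2$, then $c=0$ by Lemma 3.1.

If $e=1$, then $c(h,\cdot)$ is an invariant 1-cocycle with values in $\chi_0$, so it vanishes. By Lemma 3.1, $c$ depends on one constant. As $\delta\ell\ne0$, it is a multiple of $\delta\ell$.

If $e=0$, then $c=w\,\ell(z_Az_B)$, and there are no such pairs for $n=3$. For $n\ge5$, take $(y_1,z_B,z_C)$, where $B\sqcup C=\{2,\dots,n\}$ and $b=|B|$, $b'=|C|$ are at least $2$. The identity gives $w(\kappa(1,b)+\kappa(1,b'))=-2w=0$.

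There remains $n=4$, $\beta=\frac12$. The operators $\mathcal D_i=\partial_{\xi_i}+x_i\partial_\tau$ supercommute with the action of $1,x_j,\xi_j$. By (A), a non-zero class is represented by a multiple of
$$c(f,g)=\sum\epsilon_{ijkl}\,\mathcal D_i\mathcal D_jf\cdot\mathcal D_k\mathcal D_lg.$$
Here $y_1=\tau\xi_1+\frac13\Phi\xi_1$, and $\mathcal D_m\mathcal D_1y_1=-\frac43x_m$ for $m\ne1$. So $c(y_1,z_{234})$ is a non-zero multiple of $x_2\xi_2+x_3\xi_3+x_4\xi_4$, and $Dc(y_1,z_{234})$ is a non-zero constant. The two arguments commute, so (D) applies. ∎

**Proposition 3.3.** *For $n\ge3$, the space $H^2(L;L)$ is as stated in the table for $SKO(n,n+1;\beta)$ and $SKO^\natural(n,n+1)$. It vanishes for $SKO(n,n+1;\frac{n-2}n)$ and $SKO^\sim(n,n+1)$.*

*Proof.* Let $L=B^0$. Since $L$ is perfect, $H^2(L;L)$ is the kernel of $H^2(L;Z^0)\to H^2(L;\mathcal H^0)$. By Lemma 3.2, the sequence $0\to Z^0\to F^0\to B^1\to0$ gives $H^2(L;Z^0)\cong H^1(L;B^1)$. Next, there is an exact sequence
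$$H^0(L;Z^1)=\mathbb C1\to\mathcal H^1\to H^1(L;B^1)\to H^1(L;Z^1)\to0.\tag{3.2}$$
Also $H^1(L;Z^1)\subset H^1(L;F^1)$, because $H^0(L;F^2)=0$.

The operator $\partial_\tau:F^k\to F^{k+1}$ is a multiple of $\partial D/\partial\beta$. It is therefore a derivation of the bracket, and it anticommutes with $D$. It defines a cocycle $L\to Z^1$, which spans $H^1(L;F^1)$ since $\partial_\tau h\neq0$. The first arrow in (3.2) is zero, since $1=D\Phi/n$.

Thus $H^2(L;Z^0)$ has a basis consisting of an even class $\mu$, coming from $\partial_\tau$, and a class $\nu$ when $\mathcal H^1=\mathbb C\zeta\ne0$. By (2.3), the class $\nu$ occurs for $\beta=1$, $\zeta=\eta$, and for $\beta=\frac{n+2}n$, $\zeta=\tau\eta$. It has parity $|\zeta|$ and is represented by $D(\zeta fg)$, so it lies in $H^2(L;L)$.

If $\mathcal H^0=0$, then $\mu\in H^2(L;L)$ as well. If $\beta=1$, then $\mathcal H^{-1}=0$. So the rank of $D$ on each homogeneous component of $F^{-1}$ is locally constant in $\beta$. The algebras $B^0$ then form a flat family, whose derivative is a multiple of $\mu$. If $\beta=\frac{n-2}n$, lift $\partial_\tau$ through $D$ to a map $b$ with $b(y_1)=\Phi\xi_1/(n-1)$ and $b(z_B)=0$. Then $\ell(\delta b(y_1,z_{2\cdots n}))=\pm1$, and this pair commutes. So $\mu\notin H^2(L;L)$.

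Now let $L=(1-\zeta)B^0$, and replace $D$ by $\tilde D$ throughout. The spectral sequence of the principal filtration bounds $H^q(L_0;\chi_k)$ by the groups of Lemma 3.2, so the argument up to (3.2) is unchanged. But now $1\notin(1-\zeta)B^1$, so the first arrow in (3.2) is onto and $\nu$ disappears. Furthermore,
$$\tilde D\partial_\tau+\partial_\tau\tilde D=[\partial_\tau\zeta,\cdot].$$

For $\zeta=\eta$ the right side vanishes. Then $\mu$ survives, as the derivative of the flat family $(1-\eta)B^0$.

For $\zeta=\tau\eta$, suppose that $\partial_\tau+\delta y$ takes values in $\operatorname{Ker}\tilde D$ for some $y\in F^1$. Then $\eta\pm\tilde Dy$ is an invariant of $F^2$, hence zero. This contradicts (2.3). So $H^2(L;L)=0$. ∎

## 4. Calculation of $H^2$ for $H(2n,m)$ and $L_A$

**Proposition 4.1.** *For $L=H(2n,m)$, the space $H^2(L;L)$ is spanned by the Moyal class and, if $n=1$ and $1\le m\le3$, one further class. The latter has parity $m$ and principal degree $2-m$.*

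*Proof.* Write $L=Po/\mathbb C$, where $Po=\mathbb C[[p,q]]\otimes\Lambda(m)$. The bracket has symbol $\omega(u,v)\alpha\beta+\{\alpha,\beta\}$, where $\alpha,\beta\in\Lambda(m)$. A reduced cocycle with values in $Po$, for $\mathfrak a=sp_{2n}$, has symbol
$$\sum_{r\le s}\omega(u,v)^rC_r(\alpha,\beta),\qquad C_r(1,\cdot)=0\ \text{ for } r\le2.$$
Put $z=\omega(u,v)$, $x=\omega(v,w)$ and $y=\omega(w,u)$. These are algebraically independent. The part of the cocycle identity of top degree is
$$\sum_{\rm cyc}\big((x-y)z^sC_s(\alpha,\beta)\gamma+z(x-y)^sC_s(\alpha\beta,\gamma)\big)=0.$$

For $s\ge2$, the coefficient of $xy^s$ gives $C_s(\beta\gamma,\alpha)=\beta C_s(\gamma,\alpha)$. Hence $C_s=a\alpha\beta$ for some $a\in\Lambda(m)$. For $s=2$ we have $a=C_2(1,1)=0$. For $s\ge4$, the coefficient of $zx^{s-2}y^2$ gives $a=0$. For $s=3$, the part of degree three with $\alpha=\beta=1$ gives $\{a,\gamma\}=0$, so $a$ is a constant.

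After subtracting a multiple of the Moyal cocycle, we have $s\le1$. The identity then says that $C_1$ and $C_0$ deform $\Lambda(m)$ as a unital Poisson superalgebra. This deformation is trivial by the freeness of $\Lambda(m)$ and Darboux's theorem. Reduced coboundaries have $s\le1$. So the Moyal class is a basis of $H^2(L;Po)$.

Apply Lemma 1.1 with $\mathfrak a=sp_{2n}\oplus so_m$. It shows that $H^2(L;\mathbb C)$ is spanned by the class of the extension $Po$, which dies in $H^2(L;Po)$. Hence
$$0\to H^2(L;Po)\to H^2(L;L)\to H^3(L;\mathbb C)\to H^3(L_0;\mathbb C)$$
is exact. The lemma also shows that $H^3(L;\mathbb C)=0$ if $n\ge2$ or $m=0$, and that it has dimension at most one otherwise.

Let $n=1$ and $m\ge1$. Split the bracket as $\{\,,\}_0+\{\,,\}_1$, according to the even and odd variables. Let $\int$ be the Berezin integral, and put
$$T(f,g,k)=\int k\{f,g\}_1+\sum_{\rm cyc}\int k\{f,g\}_0.$$
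Consider the cochain $\int(f\,dg-g\,df)$, with values in 1-forms in $p,q$ and trivial action. Its coboundary is $dT$. This follows from the identities
$$\sum_{\rm cyc}\{f,g\}_0\,dk=0,\qquad\sum_{\rm cyc}\int\{f,g\}_1\,dk=d\int k\{f,g\}_1.$$
So $\delta T$ is an operator with constant coefficients and constant values, and therefore $\delta T=0$.

Let $I(f)=\int f|_{p=q=0}$, and put $b(f,g)=f(0)I(g)-g(0)I(f)$. The cocycle
$$\varphi(f,g,k)=T(f,g,k)|_{p=q=0}+\sum_{\rm cyc}b(\{f,g\},k)$$
vanishes when $f=1$, so it is defined on $L$. Its value on $(p,q,\xi_1\cdots\xi_m)$ is $\pm2$. By (D) it spans $H^3(L;\mathbb C)$.

The principal degrees of the arguments of $\varphi$ add up to $m-4$. So $\varphi$ vanishes on $L_0$ when $m\le3$, and it gives the additional class.

Let $m\ge4$, and suppose that $\varphi|_{L_0}=-\delta b'$. Evaluate on $(p\alpha,q\beta,\gamma)$, where $\alpha,\beta,\gamma$ are monomials in disjoint sets of odd variables, $\deg\alpha,\deg\beta\ge1$ and $\deg\gamma\ge2$. We get $b'(\alpha\beta,\gamma)=I(\alpha\beta\gamma)$. So $b'$ agrees with a supersymmetric form on both $\Lambda^2\times\Lambda^{m-2}$ and $\Lambda^{m-2}\times\Lambda^2$, which is impossible. ∎

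**Proposition 4.2.** *Let $A$ be invertible. Then $H^2(L_A;L_A)_{\bar0}=sl(U)/[A,gl(U)]$. The odd part is one-dimensional if $A$ has eigenvalues $-\frac13,-\frac23$, and is zero otherwise. For $L=HO(2,2)$ we have $H^2(L;L)=0$.*

*Proof.* For $HO(2,2)=L_A/\mathbb C$, with $A=\operatorname{diag}(0,-1)$, we saw that $H^3(L;\mathbb C)=0$. So in this case it suffices to prove $H^2(L;L_A)=0$. In all cases we may take a reduced cocycle $c$, for $\mathfrak a=sl_2$, with values in $L_A$ and annihilated by a power of the Euler field. We call the eigenvalues of $A$ *weights*.

*Step 1: $c$ vanishes on the divergence-free subalgebra $S_2$.* The $W_2$-component of $c(W_2,W_2)$ has total order one, so it is zero. Let $X_u$ be the Hamiltonian field of $e^u$. Put $z=\omega(u,u')$, $x=\omega(u,v)$ and $y=\omega(u',v)$. By the preceding proof, $c(X_u,X_{u'})=z^3e^{u+u'}\otimes e$ with $e\in U$. Moreover, $e=0$ unless $e$ has weight $1$.

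If $e\ne0$, the other weight is $-2$. For $g$ of that weight, the $W_2$-component of $c(X_u,e^vg)$ has symbol proportional to $x^2u$. The action on 1-forms is $X_u(we^k)=(\omega(u,k)w+\omega(u,w)u)e^{u+k}$. Using it, the coboundary of $x^2u$ is $z^2(yu-xu')=-z^3v$. But $[c(X_u,X_{u'}),e^vg]$ has symbol proportional to $z^3(2u+2u'+v)$. Hence $e=0$.

Now $X\mapsto c(X,\cdot)$ is a 1-cocycle of $S_2$ with values in $\operatorname{Hom}(L_A/S_2,L_A)$. Here $L_A/S_2\cong\mathcal O^3$, and $L_A$ has a filtration with factors $\mathcal O$ and $\mathcal O/\mathbb C$. The symbols of the components are combinations of $x^r$ with $r\ge3$. The coboundary of $x^r$ is
$$y^r(x+z)-x(y-z)^r-x^r(y-z)+y(x+z)^r-z(x+y)^r,$$
in which the coefficient of $z^r$ is non-zero. So all the components vanish.

*Step 2: the possible components.* By Step 1, $c$ is $S_2$-invariant and depends on $X\in W_2$ only through $\sigma=\operatorname{div}X$, which has weight $0$. The symbol $\omega(u,v)^r$ is $S_2$-invariant only for $r\le1$. So the invariant operators $\mathcal O\times\mathcal O\to\mathcal O$ are spanned by $fg$ and $\{f,g\}$. Composing with $d$, one finds that those with values in $\Omega^1$ are spanned by $f\,dg$, $g\,df$ and $d\{f,g\}$ (cf. [G]).

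Let the arguments have weights $\alpha$ and $\gamma$. Then $fg$ must take values of weight $\alpha+\gamma$, and $\{f,g\}$ values of weight $\alpha+\gamma+1$. The operator $f\,dg$ requires $\alpha+\gamma=-1$, and $d\{f,g\}$ requires $\alpha+\gamma=-2$.

*Step 3: $A$ is invertible.* An even cocycle varies $A$ and the form $m(y,z)=\langle y,Az\rangle$ in the bracket $m(df,g)+m(dg,f)$. Invariance under $W_2$ means that $m(A\cdot,\cdot)$ is skew and that $m(A\cdot,\cdot)+m(\cdot,A\cdot)=-m$. These conditions say that $m$ is proportional to $\langle\cdot,A\cdot\rangle$ and that $\operatorname{tr}A=-1$. The even reduced 1-cochains annihilated by a power of the Euler field are constant endomorphisms of $U$. This gives the even part.

For an odd cocycle there are two possibilities. If the weights are $-\frac13,-\frac23$, there is the product $fg$ of two elements of weight $-\frac13$. It is proportional to the cocycle $D(\tau\eta fg)$ for $\beta=2$, and there are no odd 1-cochains of the required weight.

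If the weights are $1,-2$, we may have $c(X,X')=a\{\sigma,\sigma'\}$ and $c(X,g)=b\,d\{\sigma,g\}$, with $g$ of weight $-2$. The identity on $(X,g,g)$ gives $b=0$. The identity on $(X,X',g)$ then gives $a=0$.

*Step 4: $A=\operatorname{diag}(0,-1)$.* Let $f$ have weight $0$ and $g$ weight $-1$. Terms in which $f$ is not differentiated are excluded.

An even cocycle has $c(X,g)=a\sigma g+a'\{\sigma,g\}$ and $c(f,g)=a''g\,df$. The identity on $(X,X',g)$ gives $2a'\{\sigma,\sigma'\}g=0$, and the identity on $(X,f,g)$ gives $a=0$. The last term is the coboundary of a rescaling of $g$.

An odd cocycle has only the components $c(X,g)\in W_2$ and $c(f,g)=a\{f,g\}$. Subtracting a multiple of the coboundary of $X\mapsto\sigma$ makes $a=0$. The identity on $(X,f,g)$ then says that the vector field $c(X,g)$ annihilates every $f$. So $c=0$. ∎

## 5. Calculation of $H^2$ for $S(m,n)$ and the remaining algebras

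Write $\partial'_j=\partial/\partial\xi_j$. For $X\in S(3,2)$, let $X^a$ be the coefficient of $\partial'_a$, and put
$$c(X,Y)=\sum\epsilon_{ijk}\,\epsilon_{ab}\,(\partial_iX^a)(\partial_jY^b)\,\partial_k.\tag{5.1}$$

**Proposition 5.1.** *Let $L=S(m,n)$, where $(m,n)\ne(2,0),(2,1)$. Then $H^2(L;L)=0$, except for $S(3,0)$ and $S(3,2)$. In these two cases it is spanned by $\operatorname{tr}(dJ_X\wedge dJ_Y)$, where $J_X$ is the Jacobi matrix, and by (5.1), respectively.*

*Proof.* We use (B) with the even part of $sl(m|n)$. Under the diagonal torus of $gl(m|n)$, invariant cochains have weights $k\rho$, where $\rho=\sum\operatorname{wt}x_i-\sum\operatorname{wt}\xi_j$. The principal degree of such a cochain is $k(m-n)$.

The invariants in $L_0$ lie in the perfect subalgebra $sl(m|n)$; for $m=1$, recall that $\xi_1\cdots\xi_n\partial_1\notin L$. So $H^1(L_0;\mathbb C)=0$. Since $L$ is perfect and the divergence is onto, $H^2(L;L)$ embeds in $H^2(L;W(m,n))=H^2(L_0;V)$. Here $V$ is the space of constant fields. Cochains on $L_0$ with values in $V$ have negative degree, so $k(m-n)<0$.

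*Case $m>n$, $k<0$.* Each argument contributes one symmetric power of the span of the $x_i$, and the value contributes at most one more vector. Their product must contain a Young diagram with $m$ rows of length at least $|k|$. Hence $m=3$ and $k=-1$, the value lies in the span of the $\partial_i$, and the symbol has the factor $u\times v$. There are no 1-cochains of this weight.

For $n=0$, the only symbol on $(ae^u,be^v)$ is $\langle a,v\rangle\langle b,u\rangle\,u\times v$. It is the symbol of the Chern cocycle $\operatorname{tr}(dJ_X\wedge dJ_Y)$, whose values lie in $\Omega^2_{cl}=S(3,0)$.

For $n=2$, the only cochain is (5.1). On $L_0$ it is pulled back from $sl(3|2)$. The only non-trivial cocycle identity is the one on three elements $x_i\partial'_a$, and it reads $\epsilon_{ab}\partial'_c+\epsilon_{bc}\partial'_a+\epsilon_{ca}\partial'_b=0$. The values of (5.1) are divergence-free.

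For $n=1$, the only cochain vanishing on $sl_3$ is $c(X,f\partial')=d(\operatorname{div}_xX)\wedge df$. It violates the identity on $(\xi\partial_1,\,x_1x_2\partial',\,x_3\partial')$.

*Case $m<n$, $k>0$.* Each argument has degree at least $-1$ in $x$, so $mk\le2$.

Let $m=2$. The only components are
$$c(\xi_A\partial_1,\xi_B\partial_2)=w(|A|)\sum_l\ell(\xi_A\xi_B\xi_l)\,\partial'_l,\qquad1\le|A|\le n-2.$$
For $n\ge4$, take $A\sqcup B\sqcup\{i,j\}=\{1,\dots,n\}$, with $r\in A$ and $B\neq\emptyset$. The identity on $(\xi_i\xi_j\partial'_r,\xi_A\partial_1,\xi_B\partial_2)$ gives $w(|A|+1)=0$. By skew-symmetry $w(1)=0$ too.

For $n=3$, the extension of $c$ to $L$ is a multiple of $\sum\epsilon_{ij}\epsilon_{abc}(\partial'_aX^i)(\partial'_bY^j)\partial'_c$, where $X^i$ is the coefficient of $\partial_i$. Its divergence is a non-zero constant on the commuting pair $(\xi_1\xi_2\partial_1,\xi_3\partial_2)$. So this class does not come from $H^2(L;L)$.

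Let $m=1$. The value $k=2$ would require the argument $\xi_1\cdots\xi_n\partial_1\notin L$, so $k=1$. For $Y\in W(0,n)_0$, put $\hat Y=Y-(\operatorname{div}Y)x\partial_1$. The only components are $c(f\partial_1,g\partial_1)\in\mathbb C\partial_1$ and
$$c(Y,f):=c(\hat Y,f\partial_1)\in\sum_l\mathbb C\partial'_l,\qquad f,g\in\Lambda(n).$$
The identity on $(x\partial'_l,f\partial_1,g\partial_1)$ expresses the first component through $c(f\partial'_l,g)$ and $c(g\partial'_l,f)$. Call this identity $(*)$. It suffices to kill $Y\mapsto c(Y,\cdot)$. This is a 1-cocycle of $W(0,n)_0$, and that algebra is generated by the fields with linear and quadratic coefficients [K1].

Put $b(f\partial_1)=\sum\ell(\xi_lf)\partial'_l$. For linear $Y$, the map $c(Y,\cdot)$ is a constant times $\operatorname{tr}(Y)\,b$. For $n=2$ this constant vanishes by $(*)$ with $f=g=\xi_1$ and $l=1$, and we are done. For $n\ge3$ it vanishes because the contraction of $c$ with an element of the torus is a cocycle, while $\delta b\ne0$.

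For quadratic $Y$ and $n\ge 3$, invariance gives
$$c(Y,f)=\sum_l\big(a\,\ell(Y(\xi_l)f)+a'\,\ell(\xi_l\operatorname{div}Y\cdot f)\big)\partial'_l.$$
Subtracting a multiple of $\delta b$ makes $a=0$. For $n=3$, the identity $(*)$ with $f=\xi_1\xi_2$, $g=\xi_1$ and $l=1$ gives $a'=0$. For $n\ge4$, take the commuting fields $Y=\xi_1\xi_2\partial'_3$ and $Y'=\xi_4(\xi_1\partial'_1+\xi_3\partial'_3)$. The identity on $(\hat Y,\hat Y',\xi_3\xi_5\cdots\xi_n\partial_1)$ gives $a'=0$. ∎

**Proposition 5.2.** *$H^2(L;L)=0$ for $L=E(5,10)$.*

*Proof.* Here $L_{\bar0}=S_5\cong\Omega^4_{cl}$ and $L_{\bar1}=\Omega^2_{cl}$, and the bracket of odd elements is the wedge product. Put $M=(L/\mathfrak t)^*$. By (1.1), $H^2(\mathfrak t;L)=\Lambda^4\mathfrak t^*$ and
$$H^1(\mathfrak t;\operatorname{Hom}(L/\mathfrak t,L))=H^5(\mathfrak t;M)\oplus H^3(\mathfrak t;M).$$
The first summand is dual to $(L/\mathfrak t)^{\mathfrak t}=sl_5\oplus\Lambda^2\mathfrak t^*$. By the sequence $0\to M\to L^*\to\mathfrak t^*\to0$, the second is built from subquotients of $\Lambda^2\mathfrak t^*\otimes\mathfrak t^*$ and $\mathfrak t^*$. None of these spaces has $sl_5$-invariants. So we may take $c$ to be invariant under $sl_5+\mathfrak t$ and to vanish on $\mathfrak t$.

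Write even arguments as $ae^u,be^v$, with $\langle a,u\rangle=\langle b,v\rangle=0$, and odd ones as $u\wedge\alpha\,e^u$, $v\wedge\alpha'e^v$. A determinant needs five distinct vectors or covectors. So the first fundamental theorem leaves three candidates:

1. the bracket $L_{\bar1}\times L_{\bar1}\to L_{\bar0}$;
2. the map $L_{\bar0}\times L_{\bar1}\to\Omega^2$ with symbol $u\wedge\iota_a(v\wedge\alpha')$;
3. the map $L_{\bar0}\times L_{\bar0}\to L_{\bar1}$ with symbol $\langle a,v\rangle\langle b,u\rangle\,u\wedge v$.

The first is a coboundary. The second does not take closed values. For the third, the cocycle identity would require $c(X,Y)\wedge\omega=0$ for all $\omega\in L_{\bar1}$, which is false. ∎

**Proposition 5.3.** *$H^2(L;L)=0$ for $W(m,n)$, $K(m,n)$, $KO(n,n+1)$, $E(1,6)$, $E(3,6)$, $E(3,8)$ and $E(4,4)$.*

*Proof.* The principal grading $L=\prod\mathfrak g_j$ is inner, so we may take a cocycle of degree zero. It defines a transitive graded Lie superalgebra $\mathfrak g^\epsilon$ over $\mathbb C[\epsilon]/(\epsilon^2)$, with $\epsilon$ even or odd. If $\mathfrak g^\epsilon_{\le0}$ is a trivial deformation, then $\mathfrak g^\epsilon$ embeds in the full prolongation of $\mathfrak g_{\le0}[\epsilon]$. If $\mathfrak g$ is itself the full prolongation, this embedding is an isomorphism onto $\mathfrak g[\epsilon]$, by comparison of ranks. This is the case for all the listed algebras except $E(1,6)$ [CK2], [Sh].

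For $W$, $K$ and $KO$, the algebra $\mathfrak g_-$ is abelian of depth one or is a non-degenerate Heisenberg superalgebra. It has no graded deformations, and $\mathfrak g_0$ consists of all its derivations of degree zero. This settles these series.

For $E(1,6)$, $E(3,6)$ and $E(3,8)$ the grading is consistent, so $\epsilon$ is even. The algebra $\mathfrak g_0$ is reductive, with centre spanned by the grading element, and $\mathfrak g_{-1}$ is irreducible. By (B), after rescaling the centre we may assume that the action of $\mathfrak g_0$ is undeformed. Each $\mathfrak g_{-j}$, $j\ge2$, is irreducible and has multiplicity one in $\mathfrak g_{-1}\otimes\mathfrak g_{-j+1}$. So the brackets in $\mathfrak g_-$ are only rescaled, and $\mathfrak g^\epsilon_{\le0}$ is trivial.

For $E(1,6)$ the prolongation is $K(1,6)$. Its component of degree one is the multiplicity-free $so_6$-module $\mathbb C^6\oplus\Lambda^3_+\oplus\Lambda^3_-$. Hence $\mathfrak g^\epsilon_1=\mathfrak g_1[\epsilon]$, and the algebra is generated in degrees at most one.

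For $E(4,4)$ we have $\mathfrak g_0=sl_4\oplus\mathbb C1\oplus S^2\oplus\Lambda^2\subset gl(4|4)$, where $\Lambda^2$ is embedded diagonally in the two odd blocks. After a conjugation, $\mathfrak g_0^\epsilon$ contains $sl_4$. It is then the graph of an $sl_4$-map $\mathfrak g_0/sl_4\to gl(4|4)/\mathfrak g_0$. Such a map can only send $1$ to a multiple of $J=\operatorname{diag}(1_4,-1_4)$, and $\Lambda^2$ to $[J,\Lambda^2]$. The first component vanishes because $J$ does not normalize $\mathfrak g_0$. The second is removed by conjugating with $1+\epsilon sJ$ for suitable $s$. ∎

## 6. Existence and uniqueness of filtered deformations

Sections 3–5 together prove the following.

**Theorem 6.1.** *Let $L$ belong to the standard list, or let $L=SKO^\natural(n,n+1)$. Then $H^2(L;L)$ is given by the table in the Introduction. In particular, the five exceptional superalgebras have no non-trivial infinitesimal deformations, even or odd.*

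**Theorem 6.2.** *The simple linearly compact Lie superalgebras $SKO^\natural(n,n+1)$, $n=2,4,6,\dots$, are pairwise non-isomorphic. None of them is isomorphic to a member of the standard list.*

*Proof.* By Theorem 6.1, a member of the list isomorphic to $SKO^\natural(n,n+1)$ must be one of $H(2k,m)$, $S(3,0)$, $S(3,2)$ and $SKO(k,k+1;\beta)$.

In each of these algebras the even part acts on the underlying even formal manifold. The image is $H(2k,0)$, $S(3,0)$, $W_3$ and $W_k$, respectively, except that it is $S(k,0)$ for $\beta=-1$. The kernel is a projective limit of finite-dimensional Lie algebras. So the image is the only infinite-dimensional simple quotient of the even part. For $SKO^\natural(n,n+1)$ this quotient is $W_n$. This distinguishes different values of $n$, and it leaves only $SKO(n,n+1;\beta)$ with $\beta\ne-1$.

In both remaining algebras, $L_{\bar0}\cap L_0$ is the preimage of the unique maximal open subalgebra of $W_n$. So it is preserved by any isomorphism. It is the semidirect sum of $gl_n$ and a pronilpotent ideal. Its Levi factors are therefore conjugate to $sl_n$ by automorphisms of $L$. The centralizer of $sl_n$ in $L_{\bar0}$ is $\mathbb Ch$, since $\eta$ is an odd element of $L$. But $\operatorname{ad}h$ is diagonal in $SKO(n,n+1;\beta)$, and it has a Jordan block in $SKO^\natural(n,n+1)$. ∎

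**Theorem 6.3.** *Let $L$ be as in Theorem 6.1. Give it any $\mathbb Z$-grading defined by degrees of the indeterminates, positive on the even ones. If $H^2(L;L)_{\bar0}=0$, any grading of finite depth with finite-dimensional components is allowed. Then $L$ has a non-trivial filtered deformation exactly in the following cases, and in each case it is unique.*

*(i) $L=SKO(n,n+1;\frac{n+2}n)$, with $n$ odd and $\deg(\tau\xi_1\cdots\xi_n)>0$. The deformation is $SKO^\sim(n,n+1)$.*

*(ii) $L=SKO(n,n+1;1)$, with $n$ even and $\deg(\xi_1\cdots\xi_n)>0$; for $n=2$ the condition is $\deg(\xi_1\xi_2)\ne0$. The deformation is $SKO^\natural(n,n+1)$.*

*(iii) $L=S(3,2)$, with $\deg(\xi_1\xi_2)>\deg(x_1x_2x_3)$. The deformation is $E(3,8)$.*

*Proof.* We list the degrees of the even classes.

- The Moyal class and the class of $S(3,0)$ have negative degree.
- The class $\mu$ and the second class of $H(2,2)$ have degree zero.
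- The class $\nu$ has the degree of the function $\zeta$.
- For $SKO(2,3;1)$, the space $sl(U)$ has degrees $0$ and $\pm\deg(\xi_1\xi_2)$.
- The class (5.1) has degree $\deg(\xi_1\xi_2)-\deg(x_1x_2x_3)$.

So $H_+$ is one-dimensional in cases (i)–(iii) and zero otherwise. Lemma 1.2 gives uniqueness and the negative statement. In (i) and (ii), existence follows from (2.4) and (2.5).

In (iii), the cocycle (5.1) depends only on the $\partial'_a$-components of its arguments, and its values have no such components. So $[\,,]+c$ is a Lie bracket. It is graded for $\deg x_i=2$, $\deg\xi_a=3$. This grading is transitive, with
$$\mathfrak g_{-3}=\langle\partial'_a\rangle,\quad\mathfrak g_{-2}=\langle\partial_i\rangle,\quad\mathfrak g_{-1}=\langle x_i\partial'_a\rangle,\quad\mathfrak g_0=sl_3\oplus sl_2\oplus\mathbb C,$$
and $\mathfrak g_{-1}$ now generates $\mathfrak g_-$. This is the non-positive part of $E(3,8)$, so the deformed algebra embeds in the full prolongation $E(3,8)$.

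As graded spaces, both algebras have even part $W_3\oplus(\mathcal O\otimes sl_2)\oplus\Omega^2_{cl}$. Both have odd part $(\Omega^0\oplus\Omega^2)\otimes\mathbb C^2$, twisted by densities of weight $-\frac12$; for $E(3,8)$ see [CCK, §8]. So the embedding is onto.

In all three cases, Theorem 6.1 shows that the deformed algebra is not isomorphic to $L$. ∎

**Remark 6.1.** In the computation preceding Proposition 4.6 of [CK1], two invariant Spencer 1-cochains $b_1,b_2$ of degree $n$ are said to have linearly independent coboundaries. For $\beta=1$, however, their span contains the restriction of $\operatorname{ad}(\tau\eta)$, which is a cocycle by formula (3.2) of that paper. So one invariant class in $H^{n,2}$ was lost. It is the leading term of the bracket (2.4) of $SKO^\natural(n,n+1)$.
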